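\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ol}{\overline}
\newcommand{\FP}{\mathrm{FP}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The identity theorem for inverse monoids]{The identity theorem for inverse monoids\\ with one defining relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Lyndon's identity theorem for every inverse monoid $M$ defined by a single relation $u=v$. If $u^{-1}v$ is neither trivial nor a proper power in the free group, the relation module is free of rank one. For a proper power we find explicit generators for the module of identities. It follows that, in Lausch's cohomology, $M$ is of type $\FP_\infty$, and has dimension at most two precisely when its subgroups are torsion-free. We then show that the idempotents beneath any element of $M$ form a finitely generated order ideal, whose generators can be computed. Hence the universal groupoid of $M$ is Hausdorff, and the word problem for $M$, which may be unsolvable, is equivalent to its restriction to idempotents. Finally, finitely generated subgroups of $M$ are finitely presented and have solvable word problem.
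\end{abstract}

\maketitle

\section*{Introduction}

Two theorems underlie the theory of one-relator groups: Magnus' solution of the word problem, and Lyndon's identity theorem \cite{Ly}, which determines the relation module and thereby the cohomology. For one-relation monoids, Kobayashi \cite{Ko} established finite derivation type, and Gray and Steinberg \cite{GS1} proved an identity theorem and deduced type $\FP_\infty$. Inverse monoids with one defining relation have appeared to be much less orderly. Gray \cite{Gr} showed that their word problem can be unsolvable, and Gray and Ru\v{s}kuc \cite{GR} that the group of units need not be a one-relator group. Ivanov, Margolis and Meakin \cite{IMM} proved that a relation $w=1$ with $w$ cyclically reduced defines an $E$--unitary monoid. For other relations this can fail, and the Sch\"utzenberger graphs then do not all embed in the Cayley graph of the maximum group image.

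In this paper we prove an identity theorem for all one-relation inverse monoids, and we locate the failure of Magnus' theorem. Ordinary monoid cohomology is not suitable here, since in that theory even a free inverse monoid is not of type $\FP_2$ \cite{GS2}. We use instead the modules of Lausch \cite{La}, and the relation module introduced by Gilbert \cite{Gi}. Gilbert and McDougall \cite{GM} obtain this module from the factorisation of a presentation map into an idempotent pure map onto a monoid $\cT$, followed by an idempotent separating map $\cT\to M$. They present it as a quotient of a free module, and describe the kernel, the \emph{module of identities}, by means of a Squier complex.

We compute the module of identities for an arbitrary relation $u=v$ in section \ref{sec:rel}. If $u^{-1}v$ is non-trivial in the free group and is the $n$th power of its root, then $n-1$ explicit identities suffice (Theorem \ref{identity}). This yields a free resolution of finite type, of length two when $n=1$ (Theorem \ref{resolution}). In section \ref{sec:idem} we give a substitute for the $E$--unitary property that holds for every relation: the idempotents beneath an element form a finite union of principal order ideals, which can be computed (Theorem \ref{beneath}). Consequently $M$ and $\cT$ have equivalent word problems, so that any unsolvability is already present in the semilattice of idempotents. In section \ref{sec:sub} we apply the same method, with results of Jaikin-Zapirain and Linton \cite{JL}, to extend Magnus' theorem to the finitely generated subgroups of $M$.

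Our main tool is the theorem of Cohen and Lyndon \cite{CL} that the normal closure of an element of a free group has a basis of conjugates of that element. The groups in the kernel of $\cT\to M$ are generated by \emph{some} of these conjugates, and in section \ref{sec:conj} we describe all such subgroups at once. The generation statement is an algebraic form of the simple connectivity of Steinberg's Sch\"utzenberger complexes \cite{St1}; for the link with immersions, see also \cite{MS}. When $n=1$, freeness of the relation module could alternatively be approached through the work of Helfer and Wise \cite{HW} and Louder and Wilton \cite{LW} on immersions. Asphericity of the group presentation is not by itself enough, as Example \ref{sphere} shows.

\section{Background and notation}

We refer to \cite{Lw} for inverse semigroups, to \cite{LS} for combinatorial group theory and to \cite{Se} for groups acting on trees.

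\subsection{Presentations}
Let $X$ be a finite set, let $A=X\sqcup X^{-1}$, and let $F$ be the free group on $X$. The inverse monoid $M=[X:\cR]$ is the quotient of $A^*$ by the congruence generated by $\cR$ and the Wagner relations
\[ yy^{-1}y=y, \qquad yy^{-1}zz^{-1}=zz^{-1}yy^{-1} \qquad (y,z\in A^*). \]
A word $w$ has images $\ol w\in F$ and $[w]\in M$. For $g\in F$ we write $[g]$ for the image in $M$ of the reduced word $g$. Then $[w]\leq[\ol w]$ in the natural partial order. We call $w$ a \emph{Dyck word} if $\ol w=1$. The semilattice of idempotents $E(M)$ consists of the images of the Dyck words.

\begin{defn}
An element $g\in F$ \emph{names} $m\in M$ if there is a word $w$ with $\ol w=g$ and $[w]=m$.
\end{defn}

If $g$ names $m$ and $g'$ names $m'$, then $gg'$ names $mm'$ and $g^{-1}$ names $m^{-1}$. In particular the names of an idempotent $e$ form a subgroup $K_e$ of $F$.

\begin{lemma}\label{names}
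Let $m\in M$ and $e=m^{-1}m$. Then $g$ names $m$ if and only if $m\leq[g]$. In that case $m=[g]e$, and the set of all names of $m$ is $gK_e$.
\end{lemma}

\begin{proof}
If $g$ names $m$ then $m\leq[g]$, since $[w]\leq[\ol w]$. If $m\leq[g]$ then $m=[g]e$, which is represented by the word $g$ followed by a Dyck word for $e$. Finally, if $g$ and $g'$ name $m$ then $g^{-1}g'$ names $e$, and if $k\in K_e$ then $gk$ names $me=m$.
\end{proof}

\subsection{Modules over inverse monoids}
An $M$--module in the sense of Lausch \cite{La} has an abelian group for each $e\in E(M)$, its \emph{component} at $e$, and $t\in M$ acts by a homomorphism $a\mapsto a\lhd t$ from the component at $e$ to that at $t^{-1}et$. The $M$--modules form an abelian category in which exactness is tested on components \cite{La,Lo}. For $e,f\in E(M)$ we put
\[ L(f,e)=\{m\in M : m^{-1}m=e,\ mm^{-1}\leq f\}. \]
The \emph{free module} $\cF(f)$ has as its component at $e$ the free abelian group on $L(f,e)$, with $m\lhd t=mt$. It is freely generated by $f\in L(f,f)$. General free modules are direct sums of these, and projective modules are their summands.

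The trivial module $\underline\Z$ has every component equal to $\Z$, with $M$ acting by identity maps. The \emph{cohomological dimension} of $M$ is the projective dimension of $\underline\Z$, and $M$ is \emph{of type $\FP_\infty$} if $\underline\Z$ has a resolution by free modules of finite rank.

\subsection{Relation modules}\label{sec:GM}
We need the following facts from \cite[sections 3 and 4]{GM}. The map from the free inverse monoid on $X$ onto $M$ factors through an $E$--unitary inverse monoid $\cT$ with maximum group image $F$, and $\cT\to M$ is idempotent separating. The preimage of $e\in E(M)$ in $\cT$ is a group that embeds in $F$, and its image is evidently $K_e$. The \emph{relation module} $\cK$ has components $K_e^{ab}$, and the action of $t\in M$ is induced by $k\mapsto g^{-1}kg$, for any name $g$ of $t$. By \cite[Theorem 3.5]{GM}, $\cK$ is the first homology of the Sch\"utzenberger graph, whose chain complex therefore gives an exact sequence
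\begin{equation}\label{graphseq}
0\to\cK\to\bigoplus_{x\in X}\cF([x^{-1}x])\to\cF(1)\to\underline\Z\to0 .
\end{equation}

A defining relation $u=v$ determines a \emph{relator} $\rho=\ol{u^{-1}v}\in F$ and an idempotent $f=[u^{-1}u]=[u^{-1}v]$. Thus $\rho\in K_f$, and there is a module map $\partial:\cF(f)\to\cK$ taking $f$ to the class of $\rho$. Explicitly,
\begin{equation}\label{bdry}
\partial(m)=\text{the class of }g^{-1}\rho g\text{ in }K_e^{ab},\quad\text{where $g$ names $m\in L(f,e)$.}
\end{equation}
The sum of these maps over all the defining relations is the free presentation of $\cK$ in \cite[Theorem 4.10]{GM}, and its kernel is the \emph{module of identities}.

\subsection{One-relator groups}\label{sec:magnus}
Let $1\neq\rho\in F$, let $N$ be the normal closure of $\rho$, and let $G=F/N$. We recall the Magnus--Moldavanski\u{\i} induction \cite[section IV.5]{LS}, for which we may take $\rho$ to be cyclically reduced. By Magnus' theorems, $G$ has solvable word problem, and a subset of $X$ that omits a letter of $\rho$ freely generates a subgroup of $G$ with solvable membership problem. One of the following cases occurs.

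\begin{enumerate}[(i)]
\item $\rho$ is a power of a letter $a$. Then $F=\langle a\rangle*F_1$ and $G=C*F_1$, with $F_1$ free and $C$ finite cyclic.

\item Some letter $t$ of $\rho$ has exponent sum zero. Then $\rho$ is a shorter cyclically reduced word in the elements $x_i=t^{-i}xt^i$ with $x\in X\setminus\{t\}$. Let $\mu$ and $\nu$ be the least and greatest subscripts that occur. Let $F_0$ be the free group on the $x_i$ with $\mu\leq i\leq\nu$, let $N_0$ be the normal closure of $\rho$ in $F_0$, and put $G_0=F_0/N_0$. Let $V_+$ and $V_-$ be generated by those $x_i\in F_0$ with $i<\nu$ and $i>\mu$ respectively. Then $V_+$ and $V_-$ embed in $G_0$, and $F$ and $G$ are HNN extensions of $F_0$ and $G_0$ in which $t^{-1}V_+t=V_-$.

\item Two letters $t,a$ have non-zero exponent sums $\alpha,\beta$. The substitution $t=yx^{-\beta}$, $a=x^\alpha$ embeds $F$ in the free group $F'$ on $x$, $y$ and the remaining letters. If $N'$ is the normal closure of $\rho$ in $F'$ then $N=F\cap N'$, since $F'/N'$ is obtained from $G$ by adjoining a root to the element $a$ of infinite order. The cyclic reduction of $\rho$ in $F'$ either omits $x$ and is shorter than before, or falls under (ii) with stable letter $x$, and then yields a word shorter than the original.
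\end{enumerate}

So a property holds for all pairs $(F,\rho)$ if it holds in case (i), passes from $(F_0,\rho)$ to $(F,\rho)$ in case (ii), and passes from $(F',\rho)$ to $(F,\rho)$ in case (iii).

\section{Subgroups generated by conjugates of a relator}\label{sec:conj}

For the moment let $N$ be any free group, with basis $B$, and write $B^N$ for the set of conjugates in $N$ of elements of $B$. The \emph{coset graph} $\Delta$ of a subgroup $K\leq N$ has vertices $Kh$, with an edge labelled $b\in B$ from $Kh$ to $Khb$. Its fundamental group at the vertex $K$ is $K$. By a \emph{loop} we mean a single edge whose ends coincide.

An element $c=hbh^{-1}\in B^N$ lies in $K$ if and only if the edge labelled $b$ at $Kh$ is a loop. Since $c$ determines $b$ and the coset $h\langle b\rangle$, this loop depends only on $c$. In this way \emph{the loops of $\Delta$ correspond bijectively to the $K$--conjugacy classes in $K\cap B^N$}.

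\begin{defn}
Let $w=b_1^{\varepsilon_1}\cdots b_\ell^{\varepsilon_\ell}$, with $b_i\in B$ and $\varepsilon_i=\pm1$, and let $h_i$ be its prefix of length $i$. We put $c_i(w)=h_{i-1}b_ih_{i-1}^{-1}$. A set $I\subseteq\{1,\dots,\ell\}$ is a \emph{deletion set} for $w$ if deleting the letters in the positions $I$ leaves a freely trivial word.
\end{defn}

Parts (a) and (b) of the next lemma are a special case of the Kurosh subgroup theorem. They are closely related to the theorem of Ivanov, Kadantsev and Kuznetsov \cite{IKK} that subquandles of free quandles are free.

\begin{lemma}\label{tree}
Let $K$ be generated by a subset $\cC$ of $B^N$. Then removing the loops from $\Delta$ leaves a tree. Moreover:
\begin{enumerate}[(a)]
\item every element of $K\cap B^N$ is conjugate in $K$ to an element of $\cC$;
\item $K$ has a basis consisting of one element from each $K$--conjugacy class in $K\cap B^N$;
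\item a word $w$ on $B$ lies in $K$ if and only if it has a deletion set $I$ with $c_i(w)\in K$ for all $i\in I$;
\item if $B_0\subseteq B$ and $N_0=\langle B_0\rangle$, then $K\cap N_0$ is generated by a subset of $B_0^{N_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta'$ be the connected graph obtained by removing the loops that correspond to elements of $\cC$. Collapsing these loops retracts $\Delta$ onto $\Delta'$. The induced surjection $K\to\pi_1(\Delta')$ kills the generating set $\cC$, and so $\Delta'$ is a tree. In particular $\Delta'$ has no loops, which proves the first assertion and (a).

The maximal tree $\Delta'$ gives a basis of $K$ with one element $hbh^{-1}$ for each loop, where $b$ labels the loop and $h$ labels the reduced path to it in $\Delta'$. This proves (b).

For (c), read $w$ from the vertex $K$. The $i$th edge is a loop exactly when $c_i(w)\in K$. If $w\in K$, omitting all the loops leaves a closed path in a tree, whose label is freely trivial. Conversely, omitting loops does not change the end of a path, so if the label that remains is freely trivial then $Kw=K$.

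Finally, the coset graph of $K\cap N_0$ in $N_0$ is a connected subgraph of $\Delta$. It is therefore a tree with loops attached, and (d) follows.
\end{proof}

We return to the normal closure $N$ of an element $\rho\neq1$ of $F$. A basis $B$ of $N$ is a \emph{Cohen--Lyndon basis} if $B^N$ is precisely the set of conjugates of $\rho$ in $F$. Such a basis exists by \cite{CL}. We need an effective version, and we obtain it by following the inductive approach of Karrass and Solitar \cite{KS}.

\begin{prop}\label{CLbasis}
The group $N$ has a recursively enumerable Cohen--Lyndon basis.
\end{prop}

\begin{proof}
We take the cases of section \ref{sec:magnus} in turn.

In case (i), $N$ is freely generated by the elements $g\rho g^{-1}$, where $g$ runs over the normal forms for $C*F_1$ that do not end in a syllable from $C$. These $g$ represent the double cosets $Ng\langle a\rangle$, so this is a Cohen--Lyndon basis.

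In case (ii), $N$ acts on the Bass--Serre tree of $F$. The edge stabilisers are trivial, since $V_+$ embeds in $G$. The stabiliser of the vertex $gF_0$ is $gN_0g^{-1}$, since $G_0$ embeds in $G$. The quotient graph is the Bass--Serre tree of $G$. As membership of $V_\pm$ in $G_0$ is decidable, we can enumerate sets $\Sigma_\pm\subseteq F_0$, each containing $1$, that are left transversals for $V_\pm$ in $G_0$. Let $\Omega$ be the set of products
\[ \sigma_1t^{\varepsilon_1}\cdots\sigma_kt^{\varepsilon_k}\qquad(k\geq0,\ \varepsilon_i=\pm1) \]
in which $\sigma_i\in\Sigma_\pm$ according to the sign of $\varepsilon_i$, and $\sigma_i\neq1$ whenever $\varepsilon_i=-\varepsilon_{i-1}$. By the normal form theorem for HNN extensions, the vertices $gF_0$ with $g\in\Omega$ span a subtree that maps isomorphically onto the quotient. Hence $N$ is the free product of the groups $gN_0g^{-1}$ with $g\in\Omega$. If $B_0$ is a recursively enumerable Cohen--Lyndon basis of $N_0$, then
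\[ B=\bigcup_{g\in\Omega}gB_0g^{-1} \]
is a recursively enumerable basis of $N$. It is a Cohen--Lyndon basis because $F=N\Omega F_0$. We note for later use that $B_0\subseteq B$.

In case (iii), let $B'$ be a recursively enumerable Cohen--Lyndon basis of $N'$. Apply Lemma \ref{tree} to $N\leq N'$, taking $\cC$ to be the set of conjugates of $\rho$ in $F$. By (a) and (b), the basis constructed there is a Cohen--Lyndon basis of $N$. It consists of the elements $hbh^{-1}\in N$ in which $b\in B'$ and $h$ is a reduced word on $B'$ with $c_i(h)\notin N$ for all $i$. Membership of $N$ in $F'$ is decidable, by first testing membership of $F$ and then solving the word problem in $G$. So this basis can be enumerated.
\end{proof}

Write $\rho=s^n$, where $n\geq1$ and $s$ is not a proper power. The centraliser of $\rho$ in $F$ is $\langle s\rangle$. Its centraliser in $N$ is $\langle\rho\rangle$, since $\rho$ is conjugate in $N$ to a basis element. Thus $s$ has order exactly $n$ in $G$.

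\section{The relation module of a one-relation inverse monoid}\label{sec:rel}

From now on $M=[X:u=v]$, where $u$ and $v$ are arbitrary words. We put $\rho=\ol{u^{-1}v}$ and $f=[u^{-1}u]$.

\subsection{Bases for the kernel groups}
For $e\in E(M)$ we define
\[ D_e=\{g\in F: e\leq[g]^{-1}f[g]\}\quad\text{and}\quad\cC_e=\{g^{-1}\rho g:g\in D_e\}. \]

\begin{lemma}\label{generate}
\leavevmode
\begin{enumerate}[(a)]
\item $D_e$ is the set of names of elements of $L(f,e)$, and $\langle\rho\rangle D_eK_e=D_e$.
\item The group $K_e$ is generated by $\cC_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $g$ names $m\in L(f,e)$ then $e=m^{-1}fm\leq[g]^{-1}f[g]$. Conversely, let $g\in D_e$ and $m=[g]e$, so that $g$ names $m$. Then $m^{-1}m=e$, since $e\leq[g]^{-1}[g]$, and $mm^{-1}=[g]e[g]^{-1}\leq f$. The last assertion holds because $\rho^{\pm1}$ names $f$ and $fme=m$.

(b) If $g$ names $m\in L(f,e)$ then $g^{-1}\rho g$ names $m^{-1}fm=e$. So $\cC_e\subseteq K_e$. Now let $[w]=e$. A sequence of applications of the relations leads from a Dyck word for $e$ to $w$, and every word in the sequence represents $e$. A Wagner relation does not change the image in $F$. A step between $yuz$ and $yvz$ multiplies the image on the right by $(\ol z^{\,-1}\rho\,\ol z)^{\pm1}$, and $\ol z\in D_e$ because
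\[ e=[yuz]^{-1}[yuz]\leq[z]^{-1}f[z]\leq[\ol z]^{-1}f[\ol z]. \]
Hence $\ol w\in\langle\cC_e\rangle$.
\end{proof}

If $\rho=1$ then every $K_e$ is trivial. This is the known arboreal case \cite{Gi,MM}: $M=\cT$ is $E$--unitary, its subgroups are free, and \eqref{graphseq} is a free resolution of length one. We assume henceforth that $\rho=s^n\neq1$, and we keep the notation of section \ref{sec:conj}. The Cohen--Lyndon theorem now extends to $M$.

\begin{prop}\label{kernelbasis}
A conjugate of $\rho$ lies in $K_e$ if and only if it lies in $\cC_e$. The group $K_e$ has a basis consisting of one element from each $K_e$--conjugacy class in $\cC_e$.
\end{prop}

\begin{proof}
By Lemma \ref{generate}, $\cC_e$ generates $K_e$ and is closed under conjugation by $K_e$. Apply parts (a) and (b) of Lemma \ref{tree}, using a Cohen--Lyndon basis of $N$.
\end{proof}

\subsection{The module of identities}
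For a one-relator group, the identities come from the rotations of the relator $s^n$. In $M$ these rotations are only partially defined, and we record them by putting
\[ p_i=f[s^i]f\quad\text{and}\quad f_i=p_i^{-1}p_i\qquad(0\leq i<n). \]
Thus $p_0=f_0=f$, the element $s^i$ names $p_i$, and both $f_i$ and $p_i$ belong to $L(f,f_i)$.

\begin{lemma}\label{rotate}
Let $m,m'\in L(f,e)$, and let $g$ name $m$.
\begin{enumerate}[(a)]
\item For $0\leq i<n$, we have $s^ig\in D_e$ if and only if $m\in L(f_i,e)$. In that case $p_im$ is the unique element of $L(f,e)$ named by $s^ig$.
\item We have $\partial(m)=\partial(m')$ if and only if $m\in L(f_i,e)$ and $m'=p_im$ for some $i$ with $0\leq i<n$. This $i$ is then unique.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $mm^{-1}\leq f_i$ then $(p_im)^{-1}(p_im)=m^{-1}f_im=e$. So $p_im\in L(f,e)$, and it is named by $s^ig$. Uniqueness follows from Lemma \ref{names}. Conversely, suppose that $s^ig$ names $q\in L(f,e)$. Then $s^i$ names $qm^{-1}$, and so
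\[ qm^{-1}=fqm^{-1}f\leq f[s^i]f=p_i. \]
Therefore $mm^{-1}=(qm^{-1})^{-1}(qm^{-1})\leq f_i$.

(b) Let $g'$ name $m'$. By \eqref{bdry} and Proposition \ref{kernelbasis}, $\partial(m)=\partial(m')$ if and only if $g^{-1}\rho g$ and $g'^{-1}\rho g'$ are conjugate in $K_e$, that is, $g'\in\langle s\rangle gK_e$. By Lemma \ref{names}, this says that some $s^ig$ names $m'$. As $s^n$ names $f$ and $fm'=m'$, we may take $0\leq i<n$, and the equivalence follows from (a). If $s^ig$ and $s^jg$ both name $m'$ then $g^{-1}s^{i-j}g\in K_e\leq N$, and so $n$ divides $i-j$.
\end{proof}

\begin{thm}[Identity theorem]\label{identity}
Let $M=[X:u=v]$, where $\ol{u^{-1}v}=s^n\neq1$ and $s$ is not a proper power. The map $\partial:\cF(f)\to\cK$ is surjective, and its kernel is generated as an $M$--module by the elements
\[ f_i-p_i\qquad(0<i<n), \]
where $f_i-p_i$ lies in the component at $f_i$. In particular, if $n=1$ then the module of identities is zero and $\cK\cong\cF(f)$.
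\end{thm}

\begin{proof}
By Proposition \ref{kernelbasis}, $\partial$ maps the basis $L(f,e)$ onto a basis of $K_e^{ab}$. So $\partial$ is surjective, and its kernel at $e$ is spanned by the differences $m-m'$ with $\partial(m)=\partial(m')$. By Lemma \ref{rotate}, these are precisely the elements
\[ m-p_im=(f_i-p_i)\lhd m\qquad\text{with }m\in L(f_i,e). \]
Taking $m=e=f_i$ shows that $f_i-p_i$ is itself one of them.
\end{proof}

\subsection{A free resolution}
For $k\geq0$ we define an $M$--module $\cQ_k$. Its component at $e$ is free abelian on the tuples $(m_0,\dots,m_k)$ of elements of $L(f,e)$ with $\partial(m_0)=\dots=\partial(m_k)$, and $M$ acts by right multiplication in every coordinate. Thus $\cQ_0=\cF(f)$. The alternating sum of the maps that omit one coordinate is a module map $\cQ_k\to\cQ_{k-1}$.

\begin{thm}\label{resolution}
The inverse monoid $M$ is of type $\FP_\infty$. There is a free resolution
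\[ \cdots\to\cQ_2\to\cQ_1\to\cF(f)\to\bigoplus_{x\in X}\cF([x^{-1}x])\to\cF(1)\to\underline\Z\to0 \]
in which $\cQ_k$ has rank $n^k$. Furthermore:
\begin{enumerate}[(a)]
\item if $n=1$, then $M$ and all its subgroups have cohomological dimension at most $2$;
\item if $n>1$, then $M$ has a cyclic subgroup of order $n$ and has infinite cohomological dimension.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{rotate}(b), each basis tuple of $\cQ_k$ at $e$ is uniquely of the form $(m,p_{i_1}m,\dots,p_{i_k}m)$ with $m\in L(ff_{i_1}\cdots f_{i_k},e)$, and all such tuples occur. This description respects right multiplication, so
\[ \cQ_k\cong\bigoplus_{0\leq i_1,\dots,i_k<n}\cF(ff_{i_1}\cdots f_{i_k}). \]
At each $e$, the complex $\cQ_*\to\cK\to0$ is a direct sum indexed by the basis of $K_e^{ab}$. Each summand is the augmented complex of all tuples from a non-empty set, and so is exact. Splicing with \eqref{graphseq} gives the resolution.

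A subgroup $H$ of $M$ with identity $e$ acts freely on the right of each set $L(f',e)$. So the component at $e$ of a projective resolution of $\underline\Z$ is a projective $\Z H$--resolution of $\Z$, and the dimension of $H$ is at most that of $M$. Part (a) now follows from Theorem \ref{identity} and \eqref{graphseq}.

For (b) it remains to find the subgroup. Put $h=f_0f_1\cdots f_{n-1}$. Lemma \ref{rotate}(a), with $m=h$ and $g=1$, gives $s^i\in D_h$ for $0\leq i<n$, and hence for all $i\in\Z$. Let $q=p_1h$, the element of $L(f,h)$ named by $s$. The same lemma, with $m=q$ and $g=s$, gives $qq^{-1}\leq f_i$ for every $i$. Thus $qq^{-1}\leq h=q^{-1}q$. It follows that $hq=q=qh$ and that $(q^k)^{-1}q^k=h$ for all $k\geq1$. Now $\rho$ names both $q^n$ and $h=fh$, so $q^n=h$ by Lemma \ref{names}. Hence $q$ generates a cyclic group of order dividing $n$, and its image $s$ in the maximum group image $G$ has order $n$.
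\end{proof}

\subsection{Examples of modules of identities}
We omit square brackets in the examples, and compose partial bijections from left to right.

\begin{ex}
Let $M=[X:1=s^n]$, where $s$ is cyclically reduced and not a proper power. Then $s$ is a unit, so $f_i=1$ and $p_i=s^i$. The component $K_e^{ab}$ is free abelian on the orbits of $\langle s\rangle$ acting by left multiplication on the $\mathcal L$--class of $e$. This has the same form as Lyndon's theorem.
\end{ex}

\begin{ex}
Let $M=[a,c:c=ca^2]$. Here $f=c^{-1}c$, $p_1=faf$ and $f_1=fa^{-1}fa$. Letting $a$ transpose two points and $c$ be the identity map on one of them shows that $f_1<f$. So no other element of $L(f,f)$ has the same image under $\partial$ as $f$, whereas $f\lhd f_1=f_1$ has the same image as $p_1$.
\end{ex}

\begin{ex}\label{sphere}
Let $w=b^2ab^{-1}a$, and consider the two-relation presentation
\[ [a,b,c,d: c=ca,\ d=dw]. \]
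Its relators are $a$ and $w$. The complex of $\langle a,b\mid a,w\rangle$ is simply connected with Euler characteristic $1$, so it is contractible, and $\langle a,b,c,d\mid a,w\rangle$ is an aspherical group presentation. Nevertheless the module of identities is non-zero. Put
\[ e=(c^{-1}c)(b^3c^{-1}cb^{-3})(d^{-1}d)(bd^{-1}db^{-1}). \]
Then $e,b^{-3}e\in L(c^{-1}c,e)$ and $e,b^{-1}e\in L(d^{-1}d,e)$. The equation
\[ wa^{-1}=(b^3ab^{-3})^{-1}(bwb^{-1}) \]
in $K_e$ shows that $(b^{-3}e-e,\ e-b^{-1}e)\in\cF(c^{-1}c)\oplus\cF(d^{-1}d)$ is an identity. To see that it is non-zero, act on $\{0,1,2,3\}$ by
\[ a:0\mapsto0,\ 2\mapsto1,\ 3\mapsto3,\qquad b:0\mapsto1\mapsto2\mapsto3, \]
with $c$ and $d$ the identity maps on $\{0,3\}$ and $\{0,1\}$. Both relations hold, and $e$ acts as the identity on $\{0\}$. Hence $b^{-1}e\neq e$.
\end{ex}

\section{The idempotents beneath an element}\label{sec:idem}

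In an $E$--unitary monoid, the set of idempotents beneath an element is either empty or a principal order ideal. The next theorem shows how much of this survives for an arbitrary relation. It does not assume that $M$ has solvable word problem.

\begin{thm}\label{beneath}
Let $M=[X:u=v]$. There is an algorithm which, given a word $w$, produces a finite and possibly empty list of Dyck words $d_1,\dots,d_k$ such that, for all $e\in E(M)$,
\[ e\leq[w]\iff e\leq[d_j]\text{ for some }j. \]
\end{thm}

\begin{proof}
Since $[w]=[\ol w][w^{-1}w]$, Lemma \ref{names} shows that
\begin{equation}\label{below}
e\leq[w]\iff e\leq[w^{-1}w]\text{ and }\ol w\in K_e.
\end{equation}
We first decide whether $\ol w\in N$. If not, then $\ol w$ lies in no $K_e$ and the list is empty. Otherwise we enumerate the basis $B$ of Proposition \ref{CLbasis} until $\ol w$ is expressed as a word $W$ on $B$. For each position $i$ of $W$, we find $g_i\in F$ with $c_i(W)=g_i^{-1}\rho g_i$.

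By Lemma \ref{tree}(c), $\ol w\in K_e$ if and only if $W$ has a deletion set $I$ with $c_i(W)\in K_e$ for all $i\in I$. By Proposition \ref{kernelbasis}, $c_i(W)\in K_e$ if and only if the coset $\langle s\rangle g_i$ meets $D_e$. Let $z_{ij}$ be the reduced word for $s^jg_i$. Since $\langle\rho\rangle D_e=D_e$, we obtain
\[ c_i(W)\in K_e\iff e\leq[z_{ij}^{-1}u^{-1}uz_{ij}]\text{ for some $j$ with }0\leq j<n. \]
In view of \eqref{below}, the required list consists of the Dyck words
\[ w^{-1}w\prod_{i\in I}z_{i,j(i)}^{-1}\,u^{-1}u\,z_{i,j(i)}, \]
one for each deletion set $I$ and each function $j:I\to\{0,\dots,n-1\}$.
\end{proof}

An inverse semigroup is a \emph{weak semilattice} if the common lower bounds of any two elements form a finitely generated order ideal. Steinberg \cite{St2} proved that this holds if and only if its universal groupoid is Hausdorff. It can fail for finitely presented inverse semigroups \cite{SS}.

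\begin{cor}\label{hausdorff}
Every one-relation inverse monoid is a weak semilattice, and so has a Hausdorff universal groupoid.
\end{cor}

\begin{proof}
If $q\leq m$ and $q\leq m'$ then $q=me$, where $e=q^{-1}q\leq m^{-1}m'$. Conversely, if an idempotent $e$ lies beneath $m^{-1}m'$, then $me\leq m$ and $me\leq mm^{-1}m'\leq m'$. So the common lower bounds are generated by the elements $m[d_j]$, where the $d_j$ are obtained from a word for $m^{-1}m'$.
\end{proof}

\begin{thm}\label{wordproblem}
For $M=[X:u=v]$, the following problems are Turing equivalent:
\begin{enumerate}[(a)]
\item the word problem for $M$;
\item deciding whether two Dyck words are equal in $M$;
\item the word problem for the monoid $\cT$ of section \ref{sec:GM}.
\end{enumerate}
\end{thm}

\begin{proof}
Problem (b) is a special case of (a). In any inverse monoid,
\[ m=m'\iff m^{-1}m=m'^{-1}m'\ \text{ and }\ m^{-1}m\leq m^{-1}m'. \]
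Indeed the inequality gives $m\leq mm^{-1}m'\leq m'$, and then $m=m'm^{-1}m=m'$. The first condition on the right is an instance of (b). By Theorem \ref{beneath}, the second holds if and only if $m^{-1}m[d_j]=m^{-1}m$ for one of finitely many computable Dyck words $d_j$. So (a) reduces to (b).

As $\cT\to M$ is idempotent separating, two Dyck words are equal in $\cT$ if and only if they are equal in $M$. As $\cT$ is $E$--unitary with maximum group image $F$, words $w$ and $z$ are equal in $\cT$ if and only if $\ol w=\ol z$ and $w^{-1}w=z^{-1}z$ in $\cT$. Hence (b) and (c) are equivalent.
\end{proof}

\begin{ex}
A single idempotent need not suffice in Theorem \ref{beneath}. Let $M=[a,b,c:c=ca]$, so that $\rho=a$, and let $B$ consist of the conjugates of $a$ by elements of $\langle b,c\rangle$. Put $a'=b^{-1}ab$. The word $w=a^{-1}a'^{-1}aa'$ has deletion sets $\{1,3\}$, $\{2,4\}$ and $\{1,2,3,4\}$, which give idempotents $e_1$, $e_2$ and $e_1e_2$. Let $a=(2\,3)$ and $b=(0\,2)(1\,3)$ permute $\{0,1,2,3\}$, and let $c$ be the identity map on $\{0,1\}$. Then $e_1$ and $e_2$ act as the identity maps on $\{0,1\}$ and $\{2,3\}$. So there are exactly two maximal idempotents beneath $w$.
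\end{ex}

\subsection{Presentations with several relations}
Apart from questions of computability, we have used the hypothesis of a single relation only to obtain a Cohen--Lyndon basis. Such bases also exist for $C'(1/6)$ presentations \cite{CL}, and for $C(6)$, $C(4)$--$T(4)$ and $C(3)$--$T(6)$ presentations \cite{AD}, and so we record the general statement.

\begin{thm}
Let $M$ be defined by finitely many relations with non-trivial, pairwise non-conjugate relators $\rho_1,\dots,\rho_r$, together with any set of relations whose relators are trivial. Suppose that the normal closure $N$ of the $\rho_j$ has a basis $B$ for which $B^N$ is the set of conjugates in $F$ of the $\rho_j$. Then $\cK$ is the direct sum of $r$ cyclic modules, each presented as in Theorem \ref{identity}. The monoid $M$ is of type $\FP_\infty$ and is a weak semilattice. If no $\rho_j$ is a proper power, it has cohomological dimension at most $2$.
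\end{thm}

\begin{proof}
Define a set $\cC_{j,e}$ for each $\rho_j$ as before. A relation with trivial relator does not change images in $F$, so the proof of Lemma \ref{generate} shows that $K_e$ is generated by $\bigcup_j\cC_{j,e}$. By Lemma \ref{tree}, $K_e$ contains no other conjugates of the $\rho_j$, and $K_e^{ab}$ is free abelian on the $K_e$--conjugacy classes in this union. Classes belonging to different $j$ are distinct. Hence $\cK$ is the direct sum of the images of the $r$ maps \eqref{bdry}. The proofs of Lemma \ref{rotate} and Theorem \ref{identity}, and the construction of $\cQ_*$, apply to each summand separately. The proof of Theorem \ref{beneath} gives a finite list, without the claim of computability, if at each position of $W$ we use the relation to which that letter belongs. Corollary \ref{hausdorff} then follows as before.
\end{proof}

\section{The subgroups of a one-relation inverse monoid}\label{sec:sub}

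We return to $M=[X:u=v]$. If $M$ is $E$--unitary then its subgroups embed in $G$. In general they belong to the following class.

\begin{defn}
A \emph{$\rho$--section} of $F$ is a group $L/K$, where $L\leq F$ and $K$ is a normal subgroup of $L$ that is generated by some set of conjugates of $\rho$ in $F$.
\end{defn}

\begin{lemma}\label{section}
Every subgroup $H$ of $M$ is isomorphic to a $\rho$--section, and the kernel of $H\to G$ is free.
\end{lemma}

\begin{proof}
Let $e$ be the identity of $H$, and let $L$ be the group of all names of elements of $H$. By Lemma \ref{names}, $g\mapsto[g]e$ is a homomorphism from $L$ onto $H$ with kernel $K_e$, and Lemma \ref{generate} applies. The kernel of $H\to G$ is $(L\cap N)/K_e$. This group acts freely on the coset graph of $K_e$ in $N$, and so acts freely on the tree of Lemma \ref{tree}.
\end{proof}

A group is \emph{coherent} if its finitely generated subgroups are finitely presented, and \emph{homologically coherent} if they are of type $\FP_2$. A $2$--complex has \emph{non-positive immersions} if every compact connected $2$--complex $Z$ that immerses in it has $\chi(Z)\leq0$ or is simply connected. We use four known results.
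\begin{enumerate}[(1)]
\item $G$ has a locally indicable subgroup $G_1$ of finite index; see \cite[section 1.1]{JL}.
\item If $U\leq F$ has finite rank $d$, there are at most $d$ double cosets $\langle s\rangle gU$ with $gUg^{-1}\cap\langle s\rangle\neq1$ \cite{HW,LW}. So the conjugates of $\rho$ in $U$ fall into at most $d$ conjugacy classes of $U$.
\item The fundamental group of a $2$--complex with non-positive immersions is homologically coherent \cite[Theorem 1.2]{JL}.
\item A homologically coherent group that acts on a tree with coherent vertex stabilisers is coherent \cite[Theorem 1.3]{JL}.
\end{enumerate}
The next proof follows the strategy used in \cite{JL} for $G$ itself.

\begin{prop}\label{coherent}
Every $\rho$--section $L/K$ is coherent.
\end{prop}

\begin{proof}
We first prove homological coherence. For this we may pass to a subgroup of finite index, and so assume that $L$ maps into $G_1$. As $G_1$ is torsion-free, each conjugate of $\rho$ in $L$ then generates its own centraliser in $L$.

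Take the covering graph of the rose on $X$ that corresponds to $L$. For each $L$--conjugacy class of conjugates of $\rho$ in $K$, attach one $2$--cell along the cyclically reduced closed path that represents it. The resulting complex $Y$ has fundamental group $L/K$, and no attaching path is a proper power. Let $Z\to Y$ be an immersion, where $Z$ is compact and connected and has $k$ two-cells. The fundamental group of the $1$--skeleton of $Z$ embeds as a subgroup $U\leq L$, of rank $d$ say, and $\chi(Z)=1-d+k$. The $2$--cells of $Z$ give $k$ conjugates of $\rho$ in $U$. No two of these are conjugate in $U$, for the corresponding cells would have the same boundary and would be folded together in $Y$.

Suppose that $U\leq N$. These $k$ elements correspond to distinct loops in the coset graph of $U$ with respect to a Cohen--Lyndon basis. So $\pi_1(Z)$ is free of rank $d-k$, and either $\chi(Z)\leq0$ or $Z$ is simply connected. If $U\not\leq N$, local indicability gives a subgroup $U'$ of index $2$ in $U$ containing $U\cap N$. Each of our $k$ conjugacy classes splits into two classes of $U'$, since the centralisers lie in $U'$. By (2), $2k\leq2d-1$, and so $\chi(Z)\leq0$. Thus $Y$ has non-positive immersions, and (3) applies.

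We now deduce coherence by the induction of section \ref{sec:magnus}. In case (iii), a $\rho$--section of $F$ is also a $\rho$--section of $F'$. In cases (i) and (ii), let $F$ act on the Bass--Serre tree of the given splitting. The group $K$ is generated by elements that fix vertices, so the quotient by $K$ is a tree. On this tree $L/K$ acts with vertex stabilisers $(L\cap V)/(K\cap V)$, where $V$ is a vertex stabiliser in $F$. In case (i) these groups are cyclic or free. In case (ii) we may conjugate $L$ and $K$ so that $V=F_0$. Then $K\cap F_0=K\cap N_0$, and Lemma \ref{tree}(d), applied to the bases $B_0\subseteq B$ of Proposition \ref{CLbasis}, shows that the stabiliser is a $\rho$--section of $F_0$. It is coherent by induction. In both cases (4) completes the proof.
\end{proof}

\begin{thm}\label{subgroups}
Every finitely generated subgroup of a one-relation inverse monoid is finitely presented and has solvable word problem.
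\end{thm}

\begin{proof}
By Lemma \ref{section} and Proposition \ref{coherent}, such a subgroup is a finitely presented $\rho$--section $H=L/K$. Choose a finitely generated $L_1\leq L$ that maps onto $H$. Then $L_1\cap K$ is the normal closure in $L_1$ of a finite set, and this set lies in the subgroup generated by finitely many conjugates $r_1,\dots,r_k\in K$ of $\rho$. Put $L_2=\langle L_1,r_1,\dots,r_k\rangle$, and let $K_2$ be the normal closure of the $r_j$ in $L_2$. We have $L_2=L_1K_2$ and $L_1\cap K\leq K_2\leq K$. Hence $L_2\cap K=K_2$ and $H\cong L_2/K_2$.

By Lemma \ref{tree}(a), a conjugate of $\rho$ lies in $K_2$ if and only if it lies in $L_2$ and is conjugate there to some $r_j$. This is decidable, since $L_2$ is a finitely generated subgroup of a free group. Given $g\in L_2$, we test whether $g\in N$. If it is, we express $g$ in the basis of Proposition \ref{CLbasis}, and Lemma \ref{tree}(c) then decides whether $g\in K_2$.
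\end{proof}

The algorithm depends on the elements $r_j$, and we do not claim that these can be found effectively from generators for $H$. The group of units of $[X:w=1]$ is finitely generated \cite{IMM,GR}, and so Theorem \ref{subgroups} applies to it. Its finite presentability was left open in \cite{GK}.

\end{document}
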